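# The Optimal Advantage over a Random Assignment for Bounded-Degree Max-CSP

Claude

*Autonomous unpublished manuscript*

## Abstract

We ask how far a polynomial-time algorithm can beat a random assignment on a Max-CSP in which each variable occurs in at most $D$ constraints. Let $\mu$ be the fraction of constraints that a random assignment satisfies in expectation. For general predicates, the known bounds on the best approximation ratio are $\mu+\Omega(1/D)$ (Håstad, 2000) and $\mu+O(1/\sqrt D)$ (Trevisan, 2001). We show that the answer is $\mu+\Theta(D^{-2/3})$. Our algorithm attains this ratio for every constant arity and alphabet, with no assumption such as triangle-freeness. We also give a Boolean predicate of arity eight for which doing better is NP-hard.

## 1 Introduction

An instance of Max-CSP is a list of constraints, each on a constant number of variables, and the goal is to satisfy as many as possible. Write $\mathrm{OPT}$ for the optimal fraction and $\mu$ for the expected fraction under a uniformly random assignment. Guessing is a $\mu$-approximation, and for many predicates any constant improvement is NP-hard [Hås01, Cha13].

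This barrier softens when the instance has *degree* at most $D$, meaning that each variable occurs in at most $D$ constraints. Håstad [Hås00] showed that ratio $\mu+\Omega(1/D)$ is then always achievable. Trevisan [Tre01] gave a degree reduction which rules out ratio $\mu+O(1/\sqrt D)$ for problems such as Max-3XOR. Kramer, Schubert and Eisert [KSE26] recently extended this bound to linear constraints over finite fields.

Following the quantum algorithm of [FGG14], Barak et al. [BMO+15] reached Trevisan's bound in two cases: Max-$k$XOR with $k$ odd, and arbitrary predicates on triangle-free instances. Their guarantee cannot hold on all instances, since the maximum cut of a clique exceeds $1/2$ by only $O(1/D)$. A clique says nothing about approximation ratios, however, because its optimum is small too. Hastings [Has19] showed that one can either improve on a random assignment or conclude that much worse assignments exist. Recent work on Max-Cut and binary CSPs [GHL+26, BGH+26, Gho26] studies a different baseline, namely SDP rounding. To our knowledge, the original gap has not been narrowed for general predicates.

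> *What is the best approximation ratio that polynomial-time algorithms can guarantee for every Max-CSP of degree $D$?*

### 1.1 Our Contributions

We determine the advantage over $\mu$ up to a constant factor. Both of the earlier bounds can be improved.

#### 1.1.1 An Algorithm for All Predicates

**Theorem 1** (Section 4). *Fix $k$ and $q$. There are $c>0$ and a randomized polynomial-time algorithm with the following guarantee. On every instance of arity at most $k$, alphabet size $q$ and degree at most $D$, the expected fraction of satisfied constraints is at least*
$$\mu+c\,(\mathrm{OPT}-\mu)^{4/3}D^{-2/3}.$$
*In particular, if no predicate is constant, the approximation ratio is $\mu+\Omega_{k,q}(D^{-2/3})$.*

The exponent of the running time does not depend on $D$.

The design has parallels in the work of Dharangutte, Liu, Manurangsi, Rafiey, Vajanopath and Zou [DLM+26] on differentially private Max-CSP. They damp the greedy step of [BMO+15] to a small amplitude. They also split the instance at a degree threshold: the high-degree side has few variables and is optimized globally, while a local rule handles the rest. We take two analogous steps, with no privacy requirement. Damping keeps the higher-order terms of the objective small. The threshold is applied to *sets* of variables, and the global step becomes a semidefinite program.

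#### 1.1.2 Matching Hardness

**Theorem 2** (Section 5). *There are a Boolean predicate $P$ of arity $8$ with $\mu=5/8$ and a constant $C$ such that the following holds for all large $D$. For degree-$D$ instances in which $P$ is applied to literals, it is NP-hard to distinguish $\mathrm{OPT}\ge 1-CD^{-2/3}$ from $\mathrm{OPT}\le 5/8+CD^{-2/3}$.*

Thus the ratio in Theorem 1 is optimal for every $k\ge8$, unless $\mathrm{NP}\subseteq\mathrm{BPP}$. The same exponent already appears for parity constraints of arity four.

**Theorem 3** (Section 5). *For every $\beta>0$ there is $C_\beta$ such that the following holds for all large $D$. For degree-$D$ instances of Max-4XOR, it is NP-hard to distinguish $\mathrm{OPT}\ge1-\beta$ from $\mathrm{OPT}\le 1/2+C_\beta D^{-2/3}$.*

So the $1/\sqrt D$ advantage for odd $k$ does not extend to $k=4$, even when $99\%$ of the constraints are satisfiable.

| Setting | Quantity | Previous algorithm | Previous hardness | This paper |
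|---|---|---|---|---|
| Worst predicate of arity $\le k$, for $k\ge 8$ | ratio $-\ \mu$ | $\Omega(1/D)$ | $O(D^{-1/2})$ | $\Theta(D^{-2/3})$ |
| Max-4XOR with $\mathrm{OPT}\ge0.99$ | value $-\ 1/2$ | $\Omega(1/D)$ | $O(D^{-1/2})$ | $\Theta(D^{-2/3})$ |

*Table 1: The best advantage achievable in polynomial time at degree $D$.*

## 2 Technical Overview

### 2.1 Where the Exponent Comes From

Normalize the objective by the number of constraints. Freeze some variables at random, and give each remaining variable a bias of size about $t$ in the direction suggested by its constraints. The first-order gain is about $t/\sqrt D$. The third-order term can be neutralized by trying several scales and signs, as in [DFKO07, BMO+15]. The fourth-order term costs $O(t^4)$. If the second-order term were harmless, then $t=D^{-1/6}$ would give an advantage of $D^{-2/3}$.

The hard instances show that the fourth-order loss is real. We replace each variable of a hard instance by a cloud of $s$ copies, and add constraints that charge $y^4$ for a cloud with average $y$. This needs degree $\Theta(s^3)$. In the NO case the charge outweighs everything else, so the best strategy is to balance all clouds. That gains only $\Theta(s^{-2})=\Theta(D^{-2/3})$.

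### 2.2 Splitting by the Degrees of Sets

The second-order term is where triangles enter, and it is not always harmless. Call a set of variables *heavy* if it lies in more than roughly $D^{2/3}$ monomials. A variable belongs to only about $D^{1/3}$ heavy sets, so we can bias the parities of all heavy sets at once.

Monomials that split into two heavy sets form a quadratic form in these parities. We optimize that form by an SDP, in the spirit of [CW04]. For all other monomials we obtain a gain without reference to the optimum.

### 2.3 Controlling the Second-Order Term

Two further steps are needed because coefficients can be large. First, we define a convex set of directions by bounding the operator norms of tensor flattenings. Flattenings play a related role in the analysis of Gaussian polynomials [DS14]. Our set is closed under the contractions that produce the second-order term. Hence its best direction has a second-order term no larger than a constant times its own gain. This gives a dichotomy: either that direction already succeeds, or all such contractions are small.

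Second, monomials that consist of three or more heavy sets may form a tensor of low rank, on which the first-order step fails. In that case we amplify two low-rank modes with Gaussian noise, let a third mode respond, and collect the gain at third order.

## 3 Preliminaries

### 3.1 Constraint Satisfaction Problems

An instance is a multiset of $m$ constraints. Each is a $\{0,1\}$-valued predicate on at most $k$ distinct variables. Degrees count multiplicity.

Most of our work concerns a polynomial on $\{\pm1\}^V$,
$$f(x)=\sum_{1\le|S|\le k}c_Sx_S,\qquad x_S=\prod_{u\in S}x_u,\qquad c_S\in\mathbb Z .$$
A *term* is a set $S$ with $c_S\ne0$. We put $c_S=0$ if $S=\varnothing$ or $|S|>k$. Define
$$w(\alpha)=\sum_{S\supseteq\alpha}|c_S|,\qquad M=\sum_S|c_S|,\qquad f^*=\max_xf(x).$$
We say that $f$ is *$\Delta$-bounded* if $w(\{u\})\le\Delta$ for all $u$. Since the coefficients are integers, each variable then lies in at most $\Delta$ terms. We identify a tuple of distinct variables with its underlying set when writing $c_a$ or $w(a)$.

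### 3.2 Tensors and Two Standard Bounds

Let $X$ be an array with several index positions, and let $K$ be a set of positions. The *flattening* $X_K$ is the matrix whose rows are indexed by the positions in $K$ and whose columns are indexed by the others. A *slice* is obtained by fixing the index at one position. We write $\|\cdot\|$ for the Euclidean norm of an array and $\|\cdot\|_{\rm op}$ for the operator norm. For $X\in\mathbb R^{V^\ell}$, put
$$\langle f,X\rangle=\sum_{a\in V^\ell\text{ with distinct entries}}c_a\,X(a).$$
Then $|\langle f,X\rangle|\le k!\,M\max_a|X(a)|$, and the pairing vanishes if $\ell>k$.

For any matrix $X$ with rows $X_a$,
$$\|X\|_{\rm op}^2\le\max_b\sum_{a:\,X(a,b)\ne0}\|X_a\|^2. \tag{1}$$
To see this, sum the inequality $(Xp)_a^2\le\|X_a\|^2\sum_{b:X(a,b)\neq0}p_b^2$ over $a$.

We also use Bonami's lemma [O'D14, Chapter 9]: a multilinear polynomial $y$ of degree $d$ in independent uniform signs and standard Gaussians satisfies $\mathbb E y^4\le9^d(\mathbb Ey^2)^2$.

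As usual, SDPs, eigendecompositions and Gaussian samples are computed to polynomially many bits, and we omit the negligible errors.

## 4 Approximating Max-CSP on Bounded-Degree Instances

Theorem 1 will follow from this statement about polynomials.

**Theorem 4.** *Let $f\neq0$ be $\Delta$-bounded, and write $f^*=\delta M$. A randomized polynomial-time algorithm finds $x\in\{\pm1\}^V$ with $\mathbb Ef(x)\ge c_k\,\delta^{4/3}\Delta^{-2/3}M$.*

The algorithm uses an amplitude $t$ and a small constant $\kappa=\kappa(k)$, which is fixed in Lemma 11. Set
$$\gamma=\frac{t}{\sqrt\Delta},\qquad\theta=\frac{\kappa}{\gamma},\qquad R=\frac{2^k\Delta}{\theta}.$$
Call $t$ *admissible* if
$$t\ge\Delta^{-1/2}\qquad\text{and}\qquad Rt^2\le1. \tag{2}$$
For admissible $t$ we have $\gamma^2\le t^4$ and $\Delta t^2\le\theta$. Throughout Sections 4.1–4.4, $t$ is admissible, and $c,C$ denote positive constants that depend only on $k$. Until $\kappa$ is fixed, they do not depend on $\kappa$.

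> **Algorithm 1.** A *candidate* is an efficiently samplable distribution on assignments.
>
> 1. **(Baselines).** Take the uniform distribution and the matching candidate of Section 4.5.
> 2. **(Perturbations).** For each admissible $t$ that is a power of two, add the candidates built in Lemmas 8, 9 and 11.
> 3. **(Output).** Sample every candidate once and return the best assignment.

Let $\mathrm{ALG}$ be the expected value of $f$ on the output. It is at least the expectation of each candidate. In particular, $\mathrm{ALG}\ge0$.

### 4.1 Small Perturbations of a Random Assignment

A *perturbation of amplitude $\tau$* consists of:

- a possibly random set $U\subseteq V$ of *live* variables;
- uniform signs $z$ on $V\setminus U$;
- real random variables $(y_u)_{u\in U}$.

Given $U$, each $y_u$ must be a multilinear polynomial of degree at most $k+1$ in $z$ and independent Gaussians, with $\mathbb Ey_u^2\le\tau^2$. Define
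$$a_j=\mathbb E\sum_{S:\,|S\cap U|=j}c_S\,z_{S\setminus U}\,y_{S\cap U}.$$
Note that $a_0=0$.

Each perturbation gives four candidates, one for each $\rho\in\{\pm1,\pm\frac12\}$. The candidate keeps $z$. It assigns the live variables independently, with means $\rho y_u$ clipped to $[-1,1]$.

**Lemma 5.** *If these four candidates are included, then*
$$\mathrm{ALG}\ge\max\Big\{a_2,\ \tfrac14\max(|a_1|,|a_3|)-|a_2|\Big\}-C\tau^4M.$$

*Proof.* Fix a term $S$ and let $Y=\max_{u\in S\cap U}|\rho y_u|$. If $|S\cap U|\ge4$, the product of the clipped means has absolute value at most $Y^4$. If $|S\cap U|\le3$, clipping has no effect when $Y\le1$, and otherwise changes the product by at most $Y^3\le Y^4$. Bonami's lemma gives $\mathbb EY^4\le C\tau^4$. So the candidate for $\rho$ has expectation at least
$$o(\rho)+\rho^2a_2-C\tau^4M,\qquad\text{where }o(\rho)=\rho a_1+\rho^3a_3.$$
The function $o$ is odd, so the better of $\rho=\pm1$ gives the first bound. For the second, use $8o(\frac12)-o(1)=3a_1$ and $o(1)-2o(\frac12)=\frac34a_3$. These show that $|o(1)|$ or $|o(\frac12)|$ is at least $\frac14\max(|a_1|,|a_3|)$. ∎

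Most of our perturbations have the following form. Let $V_1,\dots,V_\ell$ be disjoint sets of variables. For $L\subseteq[\ell]$ write $V_L=\prod_{j\in L}V_j$. Let $i\in L$, and suppose that $V_i\subseteq U$ and that $V_j\cap U=\varnothing$ for $j\in L\setminus\{i\}$. Let $X$ be an array indexed by $V_L\times\Omega$, and let $(\zeta_\omega)_{\omega\in\Omega}$ be orthonormal random variables independent of $z$. The *response of $X$ at position $i$* is
$$y_u=\sum_{a\in V_L:\,a_i=u}\ \sum_{\omega}X(a,\omega)\,\zeta_\omega\prod_{j\in L\setminus\{i\}}z_{a_j}\qquad(u\in V_i).$$
When there is no index $\omega$, we take $\zeta=1$. For $I\subseteq L$, we regard $X_IX_I^\top$ as a tensor of order $2|I|$ over $V$, padded with zeros.

**Lemma 6.** *The second moment of $y_u$ is the squared norm of the slice $a_i=u$. If there is no index $\omega$ and $U=V_i$, then $a_1=\langle f,X\rangle$. In general, the terms whose two live variables both lie in $V_i$ contribute to $a_2$ exactly*
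$$\frac12\sum_{I:\ i\in I\subseteq L}\langle f,X_IX_I^\top\rangle .$$

*Proof.* The first two claims follow from orthonormality. For distinct $u,v\in V_i$ and $S\cap U=\{u,v\}$, the expectation $\mathbb E[y_uy_vz_{S\setminus U}]$ equals $\sum X(a,\omega)X(b,\omega)$. Here the sum is over all $\omega$ and all tuples $a,b$ with $a_i=u$, $b_i=v$ and symmetric difference $S$. Group the pairs $(a,b)$ by the set $I$ of positions where they differ. The factor $\frac12$ accounts for the two orders of $u,v$. ∎

### 4.2 Controlling the Second-Order Term

For $\ell\ge1$, let $\mathcal B_\ell$ be the set of tensors $X\in\mathbb R^{V^\ell}$ such that:

- $\|X_K\|_{\rm op}\le1$ whenever $\varnothing\ne K\subsetneq[\ell]$;
- every slice has norm at most $t$;
- every entry has absolute value at most $t^2$.

Define
$$N=\max_{\ell\le k}\ \max_{X\in\mathcal B_\ell}\langle f,X\rangle .$$
Each $\mathcal B_\ell$ is symmetric, so $|\langle f,X\rangle|\le N$ for all $\ell$ and all $X\in\mathcal B_\ell$. Computing $N$ amounts to solving $k$ SDPs of size $|V|^{O(k)}$.

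**Lemma 7.** *Let $X$ be an array indexed by $V_L\times\Omega$, let $\varnothing\neq I\subseteq L$, and let $Z=X_IX_I^\top$. Write $X_a$ for the row of $X_I$ indexed by $a\in V_I$.*

1. *We have $|\langle f,Z\rangle|\le\sum_{a\in V_I}w(a)\|X_a\|^2$.*
2. *Suppose that $\|X_K\|_{\rm op}^2\le\sigma$ for all nonempty $K\subseteq I$, and that every slice at a position of $I$ has squared norm at most $\sigma t^2$. Then $|\langle f,Z\rangle|\le\sigma N$.*

*Proof.* For the first part, use $|Z(a,b)|\le\frac12(\|X_a\|^2+\|X_b\|^2)$. For fixed $a$, different tuples $b\in V_I$ disjoint from $a$ give different sets $a\cup b$. Hence $\sum_b|c_{a\cup b}|\le w(a)$.

For the second part, we show that $Z/\sigma\in\mathcal B_{2|I|}$. Each row of $X_I$ lies in a slice, so the entries of $Z$ are at most $\sigma t^2$ in absolute value. A slice of $Z$ is a slice of $X$ multiplied by $X_I^\top$, so its norm is at most $\sqrt\sigma t\cdot\sqrt\sigma$.

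Now take a nontrivial flattening of $Z$. Its rows use positions $K_1\subseteq I$ of $a$ and positions $K_2\subseteq I$ of $b$. Let $\bar K_1,\bar K_2$ be the complements in $I$. After exchanging $a$ and $b$ if necessary, both $K_1$ and $\bar K_2$ are nonempty. Let $\nu$ denote the column index of $X_I$. For unit vectors $p(a_{K_1},b_{K_2})$ and $q(a_{\bar K_1},b_{\bar K_2})$, define two arrays indexed by $(a_{\bar K_1},b_{K_2},\nu)$:
$$p'=\sum_{a_{K_1}}p(a_{K_1},b_{K_2})X(a,\nu),\qquad q'=\sum_{b_{\bar K_2}}q(a_{\bar K_1},b_{\bar K_2})X(b,\nu).$$
The bilinear form of the flattening at $(p,q)$ equals $\langle p',q'\rangle$. Since $\|p'\|\le\|X_{K_1}\|_{\rm op}$ and $\|q'\|\le\|X_{\bar K_2}\|_{\rm op}$, it is at most $\sigma$. ∎

**Lemma 8.** *$N\le C(\mathrm{ALG}+t^4M)$.*

*Proof.* Compute $\ell\le k$ and a tensor in $\mathcal B_\ell$ whose pairing with $f$ is at least $N/2$. Partition $V$ uniformly at random into $V_1,\dots,V_\ell$, and let $X$ be the restriction of the tensor to $V_{[\ell]}$. Restriction preserves membership in $\mathcal B_\ell$. A tuple with distinct entries survives with probability $\ell^{-\ell}$. By the method of conditional expectations, we can therefore find a partition with $\langle f,X\rangle\ge N/(2k^k)$.

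Take $U=V_\ell$ and the response of $\varepsilon X$ at position $\ell$, where $\varepsilon\in(0,1)$ is a constant. The amplitude is at most $t$, and $a_1\ge\varepsilon N/(2k^k)$.

For $I\ne[\ell]$, Lemma 7(2) gives $|\langle f,X_IX_I^\top\rangle|\le N$. For $I=[\ell]$, the entries of $X_IX_I^\top$ are at most $t^4$ in absolute value. Thus Lemma 6 gives $|a_2|\le\varepsilon^2(2^kN+k!\,t^4M)$. Choose $\varepsilon=2^{-k-4}k^{-k}$ and apply Lemma 5. ∎

### 4.3 Terms That Split into Two Heavy Sets

A nonempty set $\alpha$ is *heavy* if $w(\alpha)\ge\theta$, and *light* otherwise. Nonempty subsets of heavy sets are heavy. Since $\sum_{\alpha\ni u}w(\alpha)\le2^k\Delta$, each variable lies in at most $R$ heavy sets.

Let $\Gamma$ be the graph on $V$ whose edges are the heavy pairs. Its maximum degree is at most $R$. The *blocks* of a term $S$ are the connected components of $\Gamma[S]$. Every heavy subset of $S$ lies within one block.

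A term is *paired* if it has exactly two blocks and both are heavy. Let $M_0$ be the sum of $|c_S|$ over the terms that are not paired.

**Lemma 9.** *$2^{-k}\kappa\gamma\,(f^*-2^kM_0)\le\mathrm{ALG}+C(N+t^4M)$.*

*Proof.* Let $\xi$ be a centered Gaussian vector indexed by the heavy sets. Let $\Xi$ be its covariance matrix, and require $\Xi_{\alpha\alpha}\le t^2/R$. Choose $U\subseteq V$ uniformly at random, and put $p(\alpha)=\Pr[|\alpha\cap U|=1]\ge2^{-k}$. Define
$$y_u=\sum_{\alpha\text{ heavy}:\ \alpha\cap U=\{u\}}\frac{\xi_\alpha\,z_{\alpha\setminus\{u\}}}{p(\alpha)} .$$
The amplitude is at most $2^kt$. Expanding the expectation gives
$$a_2=\frac12\sum_{\alpha,\beta}\pi(\alpha,\beta)\,c_{\alpha\triangle\beta}\,\Xi_{\alpha\beta},$$
where $\pi(\alpha,\beta)$ is the probability that $\alpha\cap U$ and $\beta\cap U$ are distinct singletons, divided by $p(\alpha)p(\beta)$. We have $0\le\pi\le4^k$, and $\pi=1$ for disjoint sets.

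The algorithm chooses $\Xi$ to maximize $a_2$, which is an SDP. To bound its value from below, let $x^*$ maximize $f$ and consider $\Xi_{\alpha\beta}=(t^2/R)\,x^*_\alpha x^*_\beta$.

*Disjoint pairs* contribute $(t^2/R)\sum_Sn(S)c_Sx^*_S$, where $n(S)$ counts the unordered partitions of $S$ into two heavy sets. We have $n(S)=1$ for paired terms and $0\le n(S)\le2^k$ for all terms. So this contribution is at least $(t^2/R)(f^*-2^kM_0)$. Note that $t^2/R=2^{-k}\kappa\gamma$.

*Intersecting pairs* contribute $\sum_Sc_SZ_S$, where
$$Z_S=\frac{t^2}{2R}\,x^*_S\sum_{\alpha\triangle\beta=S,\ \alpha\cap\beta\ne\varnothing}\pi(\alpha,\beta).$$
For nonempty $S$, at most $2R$ ordered pairs have $\alpha\triangle\beta=S$, because one of the two sets contains a given element of $S$ and determines the other. Also, a given variable lies in the union of at most $2kR^2$ ordered intersecting pairs. Hence
$$|Z_S|\le4^kt^2,\qquad\sum_{S\ni u}|Z_S|\le k4^kRt^2\le k4^k .$$
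For each $\ell\le k$, place the values $Z_S$ with $|S|=\ell$ on increasing tuples. Every row and column of a nontrivial flattening then has $\ell_1$ norm at most $k4^k$, which bounds its operator norm. Every slice has squared norm at most $k16^kt^2$. So the tensor lies in $k4^k\mathcal B_\ell$, and $|\sum_Sc_SZ_S|\le CN$.

Lemma 5 completes the proof. ∎

### 4.4 The Remaining Terms

Assume $M_0>0$. We first pass to a homogeneous family of unpaired terms.

1. Choose a size $\ell$ that carries weight at least $M_0/k$.
2. By conditional expectations, find a partition $V_1,\dots,V_\ell$ of $V$ such that a $k^{-k}$ fraction of this weight is on terms with one variable in each part. Write these terms as tuples $a\in V_{[\ell]}$.
3. Classify the tuples by the collection $\{I\subseteq[\ell]:a_I\text{ is heavy}\}$, and let $\mathcal T$ be the class of largest weight.

Then
$$W:=\sum_{a\in\mathcal T}|c_a|\ge cM_0 .$$
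All tuples of $\mathcal T$ have the same pattern. We may therefore speak of heavy and light sets of positions, and of the blocks $P_1,\dots,P_r$ of $[\ell]$.

Let $B(a)=\operatorname{sign}(c_a)$ for $a\in\mathcal T$, and $B(a)=0$ otherwise. Then $\langle f,B\rangle=W$ and $\|B\|^2\le W$. Every slice of $B$ has squared norm at most $\Delta$.

**Lemma 10.** *Let $P\subseteq L$ be a block, and let $X$ be indexed by $V_L\times\Omega$. Suppose that $X(a,\omega)\ne0$ only if $a_P$ is the restriction of a tuple of $\mathcal T$. Suppose also that all slices at positions of $P$ have squared norm at most $\sigma t^2$. Then $|\langle f,X_IX_I^\top\rangle|\le\sigma N$ for every nonempty $I\subsetneq P$. The same holds for $I=P$ if $\|X_P\|_{\rm op}^2\le\sigma$.*

*Proof.* Let $\varnothing\ne K\subsetneq P$. Since $P$ is connected, there is a heavy pair of positions $i\in K$ and $i'\in P\setminus K$. A column of $X_K$ fixes $a_{i'}$. In every row that is nonzero in this column, $a_i$ is one of at most $R$ neighbors of $a_{i'}$ in $\Gamma$. These rows lie in at most $R$ slices. By (1) and (2), $\|X_K\|_{\rm op}^2\le R\sigma t^2\le\sigma$. Now apply Lemma 7(2). ∎

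**Lemma 11.** *If $\kappa=\kappa(k)$ is small enough, then $\gamma M_0\le C(\mathrm{ALG}+N+t^4M)$.*

*Proof.* It suffices to show that
$$\mathrm{ALG}\ge c\gamma W-C(\kappa\gamma W+N+t^4M), \tag{3}$$
since we can then fix $\kappa\le c/(2C)$. We repeatedly use $\theta\gamma^2=\kappa\gamma$. The terms of $\mathcal T$ are not paired, so one of the following two cases applies.

**Case I: $r=1$, or some block is light.** Let $P$ be the only block or a light block. Pick $i\in P$, set $U=V_i$, and take the response of $X=\gamma B$ at position $i$. The amplitude is at most $t$, and $a_1=\gamma W$. We bound $|\langle f,X_IX_I^\top\rangle|$ for each $I\ni i$.

- If $I$ is light, Lemma 7(1) gives $\theta\gamma^2\|B\|^2\le\kappa\gamma W$.
- If $I$ is heavy and $I\ne P$, then $I\subsetneq P$, and Lemma 10 gives $N$.
- If $I=P$ is heavy, then $I=[\ell]$. The entries of $X_IX_I^\top$ are at most $\gamma^2\le t^4$ in absolute value, which gives $k!\,t^4M$.

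Lemmas 5 and 6 now yield (3).

**Case II: $r\ge3$ and all blocks are heavy.** We decompose $B$ spectrally along its first three blocks.

For $h\in\{1,2,3\}$, let $G_h=B_{P_h}B_{P_h}^\top$. Vectors in the range of $G_h$ are supported on restrictions of tuples of $\mathcal T$. For every $i\in P_h$ and $u\in V_i$,
$$\sum_{a:\,a_i=u}G_h(a,a)\le\Delta. \tag{4}$$

Put $\Lambda=\Delta/t^2$. Let $\Pi_h^{(-1)}$ project onto the eigenspaces of $G_h$ with eigenvalue in $(0,\Lambda]$. For $j\ge0$, let $\Pi_h^{(j)}$ project onto those with eigenvalue in $(4^j\Lambda,4^{j+1}\Lambda]$. We let these matrices act on the $P_h$-index of a tensor. Projectors for different $h$ commute, and
$$B=\sum_{j_1,j_2,j_3\ge-1}\Pi_1^{(j_1)}\Pi_2^{(j_2)}\Pi_3^{(j_3)}B .$$
Group the summands by $j=\min(j_1,j_2,j_3)$ and by the first $h$ that attains this minimum. Since $3\sum_{j\ge-1}2^{-j}=12$, some group sums to a tensor $Y$ with
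$$\langle f,Y\rangle\ge2^{-j}W/12. \tag{5}$$

Rename the blocks so that $h=3$. Then $Y=\Pi_1\Pi_2\Pi_3B$, where $\Pi_3=\Pi_3^{(j)}$ and $\Pi_1,\Pi_2$ are spectral projectors of $G_1,G_2$. If $j\ge0$, then $\Pi_1$ and $\Pi_2$ involve only eigenvalues above $4^j\Lambda$. If $j=-1$, each of them projects either onto the eigenvalues above $\Lambda$ or onto the whole range.

The projectors $\Pi_1,\Pi_2$ act on the columns of $B_{P_3}$, so $Y_{P_3}Y_{P_3}^\top\preceq\Pi_3G_3\Pi_3\preceq G_3$. Together with (4), this gives
$$\|Y_{P_3}\|_{\rm op}^2\le4^{j+1}\Lambda,\qquad\text{and slices of $Y$ at positions of $P_3$ have squared norm}\le\Delta. \tag{6}$$

*Claim. If $I$ meets both $P_3$ and its complement, then*
$$|\langle f,Y_IY_I^\top\rangle|\le4k\,\theta W. \tag{7}$$

To prove the claim, pick $i\in I\cap P_3$ and $i'\in I\setminus P_3$. For a tensor $T$, let $T_{u,v}$ be the subarray with $a_i=u$ and $a_{i'}=v$. Define a seminorm by
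$$|T|_w^2=\sum_{u,v}w(\{u,v\})\,\|T_{u,v}\|^2 .$$
By Lemma 7(1) and the inequality $w(a_I)\le w(\{a_i,a_{i'}\})$, it suffices to show $|Y|_w^2\le4k\theta W$.

Call a spectral projector *high* if it involves only eigenvalues above $\Lambda$. The projector onto the range of $G_h$ fixes $B$, and $\Pi_3^{(-1)}$ is such a projector minus a high one. So $Y$ is either one tensor, or the difference of two tensors, of the following form: $T$ is obtained from $B$ by applying high projectors to some of the three blocks. We show that $|T|_w^2\le k\theta W$ for each such $T$.

- Suppose that no projector acts on the block of $i$ or on the block of $i'$. Then $\|T_{u,v}\|\le\|B_{u,v}\|$. The positions $i,i'$ lie in different blocks, so $B_{u,v}\ne0$ only for light pairs. Hence $|T|_w^2\le\theta W$.
- Otherwise, by symmetry, assume that a high projector $\Pi$ acts on the block $P_h$ containing $i$. Write $T=\Pi T'$ with $\|T'\|\le\|B\|$. Since $\Pi\preceq G_h/\Lambda$, (4) gives $\sum_{a:a_i=u}\Pi(a,a)\le t^2$. By Cauchy–Schwarz, $\|T_{u,v}\|^2\le t^2\|T'_v\|^2$, where $T'_v$ is the slice $a_{i'}=v$. Since $\sum_{u\neq v}w(\{u,v\})\le k\Delta$, we get $|T|_w^2\le k\Delta t^2W\le k\theta W$.

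The triangle inequality proves the claim. We now build the perturbation.

*Subcase $j=-1$: a first-order gain.* Pick $i\in P_3$, set $U=V_i$, and take the response of $X=\gamma Y$ at position $i$. By (6), the amplitude is at most $t$ and $\|X_{P_3}\|_{\rm op}^2\le\gamma^2\Lambda=1$. By (5), $a_1\ge\gamma W/6$.

In the formula of Lemma 6, each $I\subseteq P_3$ contributes at most $N$ in absolute value, by Lemma 10. Each other $I$ contributes at most $4k\kappa\gamma W$, by (7). Lemma 5 yields (3).

*Subcase $j\ge0$: a third-order gain.* Put $\sigma=16^j$. Pick $i_h\in P_h$ for $h=1,2,3$, and set $U=V_{i_1}\cup V_{i_2}\cup V_{i_3}$. Let $g^1,g^2$ be independent standard Gaussian vectors indexed by $V_{P_1},V_{P_2}$. We use three responses.

- For $h=1,2$, take the response of $X^h=\sqrt\sigma\,\Pi_h$ at position $i_h$. Here $L=P_h$, the index $\omega$ is the column index of $\Pi_h$, and $\zeta_\omega=g^h_\omega$.
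- Take the response of $X^3=2^j\gamma Y$ at position $i_3$. Here $L=[\ell]\setminus(P_1\cup P_2)$, $\omega=(a_{P_1},a_{P_2})$, and $\zeta_\omega=g^1_{a_{P_1}}g^2_{a_{P_2}}$.

For $h=1,2$ we have $\Pi_h\preceq G_h/(4^j\Lambda)$. So (4) and (6) show that, for all three $h$, the slices of $X^h$ at positions of $P_h$ have squared norm at most $4^jt^2$. They also show that $\|X^h_{P_h}\|_{\rm op}^2\le4\sigma$. In particular, the amplitude is at most $\tau=2^jt$, and $\tau^4=\sigma t^4$.

Consider a term with $n_h$ live variables in $V_{i_h}$. Negating $g^1$ or $g^2$ shows that its contribution vanishes unless $n_1+n_3$ and $n_2+n_3$ are both even.

Thus $a_2$ comes only from terms whose two live variables are in the same class. Lemma 6, Lemma 10 with $4\sigma$ in place of $\sigma$, and (7) give
$$|a_2|\le C(\sigma N+4^j\kappa\gamma W)\le C\sigma(N+\kappa\gamma W).$$
Similarly, $a_3$ comes only from terms with $n_1=n_2=n_3=1$. The three responses use frozen variables from disjoint classes, and $\mathbb E[(\Pi_hg^h)(g^h)^\top]=\Pi_h$. Hence, by (5),
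$$a_3=\sigma2^j\gamma\,\langle f,\Pi_1\Pi_2Y\rangle=\sigma2^j\gamma\,\langle f,Y\rangle\ge\sigma\gamma W/12 .$$
Lemma 5 shows that $\mathrm{ALG}$ is at least $\sigma$ times the right side of (3). Since $\sigma\ge1$ and $\mathrm{ALG}\ge0$, this proves (3). ∎

### 4.5 Combining the Candidates

*Proof of Theorem 4.* With $\kappa$ fixed, Lemmas 8, 9 and 11 give $\gamma f^*\le C(\mathrm{ALG}+t^4M)$. So for every admissible power of two $t$,
$$\mathrm{ALG}\ge\Big(\frac{c\,\delta t}{\sqrt\Delta}-Ct^4\Big)M. \tag{8}$$
Let $\eta=\eta(k)$ be small, and let $t$ be the largest power of two that is at most $\eta\,\delta^{1/3}\Delta^{-1/6}$. Since $\delta\le1$, we have $Rt^2=2^k\sqrt\Delta\,t^3/\kappa\le2^k\eta^3/\kappa\le1$.

If $\delta\ge(2/\eta)^3/\Delta$, then $t\ge\Delta^{-1/2}$, so $t$ is admissible. In this case (8) gives
$$\mathrm{ALG}\ge(c\eta/2-C\eta^4)\,\delta^{4/3}\Delta^{-2/3}M,$$
which suffices for small $\eta$.

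Otherwise $\delta^{4/3}\Delta^{-2/3}\le(2/\eta)^4\Delta^{-2}$. Here we use the *matching candidate*, a version of the matching step in [DLM+26]. Greedily select disjoint terms in decreasing order of $|c_S|$. Each selected term meets at most $k\Delta$ terms, so the selected terms have total weight at least $M/(k\Delta)$.

Independently for each selected $S$, draw its variables with density $1+\varepsilon\operatorname{sign}(c_S)x_S$ relative to the uniform distribution. Draw all other variables uniformly. An unselected monomial has mean zero unless it is a union of at least two selected terms, in which case its mean is at most $\varepsilon^2$ in absolute value. With $\varepsilon=1/(2k\Delta)$,
$$\mathbb Ef\ge\frac{\varepsilon M}{k\Delta}-\varepsilon^2M=\frac{M}{4k^2\Delta^2}.$$

There are $O(\log\Delta)$ values of $t$. Every matrix and SDP above has size $|V|^{O(k)}$, so the algorithm runs in polynomial time. ∎

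*Proof of Theorem 1.* First let $q=2$, and put $f=2^k(\mathrm{val}-\mu m)$, where $\mathrm{val}$ counts satisfied constraints. The Fourier coefficients of a predicate are multiples of $2^{-k}$, and their absolute values sum to at most $2^k$. Hence $f$ has integer coefficients, is $4^kD$-bounded, and has $M\le4^km$. If $f=0$, every assignment is optimal. Otherwise Theorem 4 gives
$$\mathbb Ef\ge c_k(f^*)^{4/3}M^{-1/3}(4^kD)^{-2/3},\qquad f^*=2^k(\mathrm{OPT}-\mu)m,$$
which is the claimed bound.

For general $q$, identify the alphabet with $\mathbb Z_q$. Represent each variable $v$ by $\lceil\log_2q\rceil$ bits. Decode the bits as their integer value plus $r_v$ modulo $q$, where the shifts $r_v$ are independent and uniform. The resulting Boolean instance has constant arity, degree at most $D$, and the same optimum. Its random-assignment value $\mu'$ satisfies $\mathbb E\mu'=\mu$ and $\mu'\le\mathrm{OPT}$. Apply the Boolean case, and then Jensen's inequality for $x\mapsto x^{4/3}$.

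Finally, if no predicate is constant, then $q^{-k}\le\mu\le1-q^{-k}$. If $\mathrm{OPT}\le(1+\mu)/2$, the ratio is at least $2\mu/(1+\mu)=\mu+\Omega_{k,q}(1)$. Otherwise $\mathrm{OPT}-\mu\ge q^{-k}/2$, and the value itself is $\mu+\Omega_{k,q}(D^{-2/3})$. ∎

## 5 Hardness Results

Both reductions start from the following theorem.

**Theorem 12** (Håstad [Hås01]). *Fix $\varepsilon>0$. Consider a multiset $E$ of equations over $\{\pm1\}$, where equation $e$ requires a product of four distinct variables to equal $b_e$. It is NP-hard to distinguish the YES case, where some assignment satisfies a $1-\varepsilon$ fraction, from the NO case, where none satisfies more than a $1/2+\varepsilon$ fraction.*

Let $s\ge12$ be an integer, and take $\varepsilon=s^{-2}$.

### 5.1 Expanders and Clouds

We begin with an expander replacement in the style of [PY91]. Let $O=E\times[4]$ be the set of variable occurrences. On the occurrences of each variable, place a $d$-regular multigraph whose nontrivial normalized eigenvalues have absolute value at most $\lambda$. For every constant $\lambda>0$, such graphs can be built in polynomial time for every number of vertices, with $d$ depending only on $\lambda$ [AB09, Chapters 21–22].

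Let $A$ be the random-walk operator of the union of these graphs. For $y\in[-1,1]^O$, put
$$\Psi(y)=\mathbb E_{e\in E}\Big[b_e\prod_{j=1}^4(Ay)(e,j)\Big],\qquad\|y\|_4^4=\mathbb E_{o\in O}\,y_o^4 .$$

**Lemma 13.** *In the NO case, $\Psi(y)\le2s^{-2}+16\sqrt{2\lambda}\,\|y\|_4^4$.*

*Proof.* Let $J$ average over all occurrences of the same variable. If we replace $A$ by $J$ in $\Psi$, we obtain the multilinear bias of the original system at a point of the solid cube. This is at most $2s^{-2}$.

Both $A$ and $J$ are contractions on $L_4$. The operator $A-J$ has norm at most $\lambda$ on $L_2$ and at most $2$ on $L_\infty$. By the Riesz–Thorin theorem, its norm on $L_4$ is at most $\sqrt{2\lambda}$. Hölder's inequality gives $\mathbb E_e\prod_j|h_j(e,j)|\le4\prod_j\|h_j\|_4$ for any functions $h_1,\dots,h_4$ on $O$. Replace the four factors one at a time. Each replacement costs at most $4\sqrt{2\lambda}\|y\|_4^4$. ∎

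For each $o\in O$, create a *cloud* of Boolean variables $x_{o,i}$ with $i\in\mathbb Z_s$. Let $y_o$ be their average. Let $Q_o$ be the average of $x_{o,i_1}x_{o,i_2}x_{o,i_3}x_{o,i_4}$ over all tuples of distinct indices.

**Lemma 14.** *$Q_o\ge y_o^4/2-36s^{-2}$.*

*Proof.* Put $X=sy_o$. By Newton's identities, the sum over ordered tuples of distinct indices equals
$$X^4-(6s-8)X^2+3s(s-2)\ \ge\ X^4/2-18s^2 .$$
The number of such tuples lies between $s^4/2$ and $s^4$. ∎

In the YES case, we give every variable in the cloud of $o$ the value of the original variable that occurs at $o$. We call this the *intended assignment*.

### 5.2 Hardness for Max-4XOR

*Proof of Theorem 3.* Assume $\beta<1$, and choose $\lambda$ with $16\sqrt{2\lambda}\le\beta/8$. We create two types of equations.

1. For each $e$, each choice of expander neighbors $o_j$ of $(e,j)$ for $j\in[4]$, and each $(i_1,\dots,i_4)\in\mathbb Z_s^4$, require $\prod_jx_{o_j,i_j}=b_e$. Neighbors are counted with multiplicity.
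2. For each $o$ and each tuple of distinct indices, require $\prod_jx_{o,i_j}=-1$.

As $s$ grows, the ratio of the two counts tends to a positive constant that depends only on $\beta$. Repeat each type a number of times depending only on $\beta$, so that for large $s$ the second type forms a fraction $\beta'\in[\beta/4,\beta/2]$. The degree is $O_\beta(s^3)$.

In the YES case, the intended assignment has value at least $1-\beta'-s^{-2}\ge1-\beta$. In the NO case, Lemmas 13 and 14 bound the value of every assignment by
$$\frac12+\frac{(1-\beta')\Psi(y)-\beta'\,\mathbb E_oQ_o}{2}\le\frac12+\frac12\Big(\frac\beta8-\frac{\beta'}2\Big)\|y\|_4^4+O(s^{-2})\le\frac12+O(s^{-2}).$$
Take $s=\Theta_\beta(D^{1/3})$. ∎

### 5.3 Hardness of the Approximation Ratio

The intended assignment violates every equation of the second type, so Theorem 3 does not give the ratio we need. We therefore merge the two types into one predicate that the intended assignment satisfies.

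The predicate $P$ reads bits $u_1,\dots,u_4,v_1,v_2,v_3,r\in\{\pm1\}$. Let $n$ be the number of $u_i$ that equal $v_1v_2v_3$. Then $P$ accepts if $n\ge3$, or if $n\in\{1,2\}$ and $r=1$. Checking $n=0,\dots,4$ shows that
$$\frac{P(u,v,r)+P(u,v,-r)}2=\frac58+\frac{(u_1+u_2+u_3+u_4)\,v_1v_2v_3}{8}-\frac{u_1u_2u_3u_4}{8}. \tag{9}$$
In particular, $\mu=5/8$.

*Proof of Theorem 2.* Take $\lambda=2^{-17}$. We range over all choices of:

- an equation $e$ and one of the four cyclic orderings of its occurrences;
- expander neighbors $o_1,\dots,o_4$ of these occurrences, in that order and with multiplicity;
- distinct indices $i_1,\dots,i_4\in\mathbb Z_s$.

For each choice, create a fresh variable $r$. Add the two constraints $P(u,v,r)$ and $P(u,v,-r)$, where $u_a=x_{o_1,i_a}$ for $a\in[4]$ and
$$v_1=b_e\,x_{o_2,i_2-i_1},\qquad v_2=x_{o_3,i_3-i_1},\qquad v_3=x_{o_4,i_4-i_1}.$$
The occurrences $o_1,\dots,o_4$ belong to different original variables, so each constraint has eight distinct variables. The degree is $O(d^4s^3)=O(s^3)$.

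In the YES case, the intended assignment has $n=4$ whenever $e$ is satisfied. Its value is therefore at least $1-s^{-2}$.

In the NO case, fix any assignment and choose a constraint uniformly at random. Each $o_a$ is uniform on $O$. The differences $(j_2,j_3,j_4)=(i_2-i_1,\,i_3-i_1,\,i_4-i_1)$ are uniform over triples of distinct nonzero elements. Each single index $i_a$ is uniform and independent of these differences. By (9), the value is
$$\frac58+\frac12\,\mathbb E[b_e\,y_{o_1}T]-\frac18\,\mathbb E_oQ_o,$$
where $T$ is the average of $x_{o_2,j_2}x_{o_3,j_3}x_{o_4,j_4}$ over the allowed triples.

Put $\bar y=|y_{o_2}|+|y_{o_3}|+|y_{o_4}|$. The sum of this product over all of $\mathbb Z_s^3$ is $s^3y_{o_2}y_{o_3}y_{o_4}$. The excluded triples satisfy one of six equations of the form $j_a=0$ or $j_a=j_b$. Each equation leaves some coordinate free, so the sum over its solutions has absolute value at most $s^2\bar y$. Any two of the equations have exactly $s$ common solutions. There are $s^3(1-O(1/s))$ allowed triples, so inclusion–exclusion gives
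$$T=y_{o_2}y_{o_3}y_{o_4}+O(\bar y/s+s^{-2}).$$
By Cauchy–Schwarz, $\mathbb E[|y_{o_1}|\,\bar y]\le3\|y\|_4^2$. Also $\mathbb E[b_ey_{o_1}y_{o_2}y_{o_3}y_{o_4}]=\Psi(y)$. Lemmas 13 and 14 now bound the value by
$$\frac58+\Big(\frac1{32}-\frac1{16}\Big)\|y\|_4^4+O\Big(\frac{\|y\|_4^2}{s}+\frac1{s^2}\Big)\le\frac58+O(s^{-2}),$$
where the last step maximizes a quadratic in $\|y\|_4^2$. Take $s=\Theta(D^{1/3})$. ∎

## 6 Conclusion and Open Questions

For the worst predicate of any fixed arity at least eight, the best approximation ratio at degree $D$ is $\mu+\Theta(D^{-2/3})$. Our results leave several finer questions open.

- **Individual predicates.** The exponent is $1/2$ for odd parities and $2/3$ for the predicate of Theorem 2. Which exponents occur among approximation-resistant predicates?
- **Small arity.** We do not determine the optimal ratio for arities three through seven. Theorem 3 fixes the exponent at arity four only for a constant completeness error.
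- **Dependence on the optimum.** Can the factor $(\mathrm{OPT}-\mu)^{4/3}$ in Theorem 1 be improved to $\mathrm{OPT}-\mu$?
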